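\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{asu}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\title{Indirect Inference for Gaussian Models\\ with Unknown Truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Draws from a $d$--dimensional Gaussian law are recorded only when they fall in an unknown set of constant probability, and the goal is to estimate the law within total variation $\eps$. This raises two questions: (1) how many observations are needed when the set is only known to be convex, and (2) whether polynomial time suffices when it is defined by a few inequalities. This paper answers both with an estimator that filters observed and simulated data through the same estimated selection rule and matches what remains. For convex sets and small $\eps\geq e^{-d}$, the optimal sample size and running time are $\exp(d^{1/3}\log^{2/3}(1/\eps))$, up to constants and powers of $\log d$ in the exponent. The earlier bound was $d^{\sqrt d\,\poly(1/\eps)}$. For every set defined by a fixed number of polynomial inequalities of fixed degree, the estimator runs in time $\poly(d)/\eps^{2}$.
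\end{abstract}

\section{Introduction}
Truncated data arise when a unit is recorded only if its characteristics fall in some set $S$, and leaves no trace otherwise. Surveys restricted to poor households and files of accepted applicants are examples. The recorded units do not represent the population, so their sample moments are inconsistent.

The benchmark model takes the population to be a Gaussian law $P$ on $\R^d$, with $P(S)$ bounded away from zero. When $S$ is known, $P$ can be estimated within total variation $\eps$ in time polynomial in $d/\eps$ \citep{DGTZ}. When $S$ is unknown it becomes a nuisance parameter, and it must be restricted for $P$ to be learnable. The general methods of \citet{KTZ} and \citet{LMZ} approximate $S$ to an accuracy that shrinks with $\eps$, which puts a power of $1/\eps$ in the exponent of their cost. Two questions remain. (1) For convex $S$ these methods cost $d^{\sqrt d\,\poly(1/\eps)}$; what is the true complexity? (2) For which simple sets is polynomial time possible? \citet{LMZ} pose the second question and treat halfspaces and axis--parallel boxes. To my knowledge, it was open already for two halfspaces and for an ellipsoid.

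This paper answers both questions with one method, called \textit{indirect truncation estimation}. The mean and the covariance matrix are unknown throughout.
\begin{itemize}
\item For convex $S$ and $\eps\geq e^{-d}$, the sample size and running time are at most
\[
\exp\big(Cd^{1/3}\log^{2/3}(d/\eps)\log d\big).
\]
For $\eps$ below an absolute constant, every estimator needs $\exp(cd^{1/3}\log^{2/3}(1/\eps))$ observations. The correct power of $d$ in the exponent is therefore $1/3$.
\item If $S$ is any Boolean combination of a fixed number of polynomial inequalities of fixed degree, the cost is $\poly(d)/\eps^2$.
\item If $S$ is an intersection of $k$ halfspaces, the cost is $d^{O(\log^6(3k))}/\eps^2$.
\end{itemize}

The method takes its central idea from \citet{Chen}, who extends indirect inference to nonlinear panels with fixed effects. He inserts estimates of the nuisance parameters into the simulator, computes the same statistic from observed and simulated data, and chooses the parameter of interest to make the two agree. Both statistics carry the same bias, which cancels and never has to be derived. Here the nuisance parameter is the selection rule, and the bias that cancels is the selection bias.

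That argument does not carry over directly, because it rests on uniformly consistent nuisance estimates. Learning a convex set under a known Gaussian law already takes $2^{\Omega(\sqrt d)}$ labelled observations \citep{KOS}, more than the whole budget above. This paper instead applies the estimated rule to the observed data as well as to the simulated data. The rule may then wrongly reject a constant fraction of $S$ without causing bias. Its only harmful error is to accept points outside $S$, which will be called \textit{leakage}.

No point outside $S$ is ever observed, so leakage has to be detected by comparison with simulated data, which come from an inexact parameter. The main step of the analysis shows that a parameter error of size $r$ still allows the leakage to be reduced to a small fraction of $r$. Matching then halves the parameter error, and the two steps are repeated. For sets defined by polynomial inequalities, the rule is built from polynomials whose degree depends on neither $d$ nor $\eps$. For convex sets, one further step reweights the data towards their centre by a random amount. This lowers the required degree below $\sqrt d$ at the price of discarding observations, and balancing the two costs gives $d^{1/3}$.

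\subsection*{Related Literature}
The paper draws on four lines of work. The first concerns truncated samples, studied in econometrics by \citet{Amemiya} and \citet{HW} with a known selection rule. For an unknown set, \citet{KTZ} show that finite VC dimension gives polynomial sample complexity through an inefficient search. They also give an algorithm of cost $d^{\Gamma^2\poly(1/\eps)}$ for diagonal covariance matrices, where $\Gamma$ is the Gaussian surface area of $S$. For convex sets $\Gamma$ can be of order $d^{1/4}$ \citep{Nazarov}. \citet{LMZ,LMZ2} allow general covariance matrices and other exponential families. \citet{DKPZ} prove that a power of $1/\eps$ in the exponent is unavoidable for statistical query algorithms on a class of nonconvex sets whose number of pieces grows with $1/\eps$. For $k$ halfspaces and constant $\eps$, the earlier bound $d^{O(\log k)}$ is better than the one here; the gain is in the dependence on $\eps$.

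The second line is indirect inference \citep{GMR,Smith}, in the form with estimated nuisance parameters due to \citet{Chen}. The matching equation below is the first--order condition of a logit that separates observed from simulated data. This is the noise--contrastive criterion of \citet{GH}.

The third line is learning with one--sided error. \citet{KKM} study classifiers that almost never accept a negative example, and \citet{KT} obtain them from one--sided polynomial approximations. The barriers of Section~\ref{s:theory} are a weighted variant of those approximations. Both papers use labelled negative examples. Replacing negative examples by the difference between unlabelled and positive data is a known device \citep{dPNS}, but here the law of the unlabelled data is itself the unknown. Dimension--free sandwiching of polynomial threshold functions is implicit in \citet{Kane} and \citet{STW}; the weighted version needed here is proved directly.

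The fourth line is Gaussian convex geometry. The prism argument in Lemma~\ref{l:erosion} is due to \citet{Nazarov}. The derivative of Gaussian measure under dilation, which that lemma averages, is the convex influence of \citet{DNS}. Hard instances made of many small random cuts go back to \citet{Nazarov} and \citet{KOS}. The version used here borrows the Poisson representation of max--stable processes \citep{BR}.

\subsection*{Structure of the Paper}
Section~\ref{s:model} sets out the model and Section~\ref{s:est} defines the estimator. Section~\ref{s:theory} gives its guarantee under a general condition on $S$. Section~\ref{s:app} applies it to semialgebraic and convex sets, and Section~\ref{s:lower} gives the lower bound. Section~\ref{s:concl} concludes. Appendices~\ref{a:aux} and~\ref{a:main} contain the proofs.

\section{Truncated Gaussian Model and Naive Estimator}\label{s:model}
Let $P=\mathcal N(\mu,\Sigma)$ be a nondegenerate Gaussian law on $\R^d$ and let $S$ be a measurable set. The observations are drawn from $P_S=P(\cdot\mid S)$. For functions of $x\in\R^d$, write $\E$ and $\E_S$ for expectations under $P$ and $P_S$. The norms of $L^2(P)$ and $L^r(P)$ are $\|\cdot\|$ and $\|\cdot\|_r$. For another law $N$, the norm of $L^2(N)$ is $\|\cdot\|_N$. The Euclidean and Frobenius norms are $|\cdot|$ and $\|\cdot\|_F$.

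Let $\Theta$ be the space of polynomials of degree at most two. Each $\theta\in\Theta$ defines a measure $Q_\theta(dx)=e^{\theta(x)}dx$ of total mass $Z_\theta$. When $Z_\theta$ is finite, $N_\theta=Q_\theta/Z_\theta$ is Gaussian and can be simulated. The true parameter $\theta_0$ is defined by $Q_{\theta_0}=P/P(S)$, so that
\begin{equation}\label{e:model}
P_S=\one_S\,Q_{\theta_0},\qquad N_{\theta_0}=P.
\end{equation}

\begin{example}[Truncated Regression]
Let $x=(z,y)$, where $y=z'\beta_0+u$ and $(z,u)$ is Gaussian. A household is surveyed if it passes an income test and an asset test, each linear in $x$ with unknown weights. Then $S$ is an intersection of two halfspaces. Exemptions and nonlinear scores lead to Boolean combinations of polynomial inequalities.
\end{example}

\begin{example}[Screening]
An item is kept if it passes every test in an undocumented list, and each test bounds a convex function of its characteristics. Then all that is known about $S$ is that it is convex.
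\end{example}

\subsection{The Naive Estimator}
The naive estimator ignores truncation. It is $\widehat P=\mathcal N(\widehat\mu,\widehat\Sigma)$, where $\widehat\mu$ and $\widehat\Sigma$ are the sample mean and covariance matrix. Its log density is denoted by $\widehat\theta$. Lemma~\ref{l:naive} shows that $\|\widehat\theta-\theta_0\|$ is bounded by a constant that does not depend on $d$, which makes $\widehat\theta$ a usable starting value.

\subsection{The Unknown Truncation Problem}
The error of $\widehat\theta$ does not vanish as the sample grows. If $P=\mathcal N(\mu,1)$ and $S=(-\infty,s]$, the sample mean converges to
\[
\mu-\frac{\phi(s-\mu)}{\Phi(s-\mu)}.
\]
An analytical correction needs $s$. In general it needs the whole set $S$, and any error in the estimate of $S$ passes into the corrected estimator.

\section{The Indirect Truncation Estimator}\label{s:est}
The estimator replaces $S$ by an estimated rule $g:\R^d\to[0,1]$, where $g(x)$ is the probability of keeping the point $x$. The same rule is applied to the observed and the simulated data.

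\subsection{One--Dimensional Example Revisited}
In the example above, let $\widehat s$ be the first observation. Discard all later observations above $\widehat s$. Simulate from $\mathcal N(m,1)$, discard the draws above $\widehat s$, and choose $m$ to equate the two means. Because $\widehat s\leq s$, the retained samples have exactly the same law when $m=\mu$. The population matching equation therefore holds at the truth, although $\widehat s$ is not consistent for $s$. This would fail for any $\widehat s>s$.

\subsection{Challenges due to Dimension}
In high dimension there is no cheap way to certify that a region lies in $S$. For convex $S$ the hull of the data does, but it needs exponentially many points to have appreciable probability. A rule can instead be trained to reject regions where simulated data are more frequent than observed data. However, an error $r$ in the simulator can then produce leakage of order $r$. That leakage can in turn shift second moments by $r\log(1/r)$, so nothing is gained.

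The procedure below handles both difficulties. A penalty proportional to $r$ stops the rule from reacting to the error of the simulator, which is spread over the whole space. Searching over sums of squares controls the leakage even after it is weighted by the square of any quadratic, which removes the logarithm.

\subsection{General Estimation Procedures}
The inputs are an accuracy $\eps\in(0,1/2]$, a degree $K\geq2$ and a lower bound $\alpha$ on $P(S)$. The tuning constants $R_1,\lambda,A,C_1$ depend only on $\alpha$ and are fixed in Appendix~\ref{a:main}. Set
\[
J=\lceil\log_2(1/\eps)\rceil,\quad r_j=2^{-j}/20,\quad B=(dK)^{C_1K},\quad n_j=\lceil B^62^{J+j}\rceil.
\]
Let $v(x)$ stack an $L^2(\widehat P)$--orthonormal basis of the polynomials of degree at most $K+2$. Let $v_2(x)$ stack such a basis of $\Theta$, and identify elements of $\Theta$ with their coordinates in it. Define
\[
\mathcal W=\{W\succeq0:\|W\|_F\leq B\},\qquad \mathcal B=\{b\in\Theta:\|b\|_{\widehat P}\leq R_1\}.
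\]
Write $\Pi$ for Euclidean projection and $\Lambda$ for the logistic distribution function.

Given a current parameter $\theta$ and a rule $g$, the matching step minimizes the convex function
\[
\mathcal L(b)=\E_S\big[g\log(1+e^{-b})\big]+\int g\log(1+e^{b})\,dQ_\theta
\]
over $\mathcal B$. Since $\Lambda(b)=\Lambda(-b)e^b$, its derivative in the direction $u\in\Theta$ is
\begin{equation}\label{e:match}
\mathcal L'(b)[u]=\int g\,\Lambda(-b)\,u\,dQ_{\theta+b}-\E_S\big[g\,\Lambda(-b)\,u\big].
\end{equation}
Setting it to zero equates the same weighted moments in the model at $\theta+b$ and in the data.

\medskip
\noindent\textbf{Algorithm: Computing the indirect truncation estimator.}
\begin{enumerate}[label=(\roman*)]
\item Compute $\widehat\theta$ from the number of observations in Lemma~\ref{l:naive}, and set $\widetilde\theta_0=\widehat\theta$. For $j=1,\dots,J$, put $\theta=\widetilde\theta_{j-1}$ and run (ii) and (iii). Every iteration uses a new observation $x$ and a new simulated draw $x^*\sim N_\theta$. Stop with failure if $Z_\theta=\infty$.
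\item \textit{Estimate the rule.} Start at $W_1=0$. For $i=1,\dots,n_j$, let $p_i=v'W_iv$, $g_i=\one\{p_i<1\}$ and
\begin{align*}
\Xi_i&=Z_\theta\,g_i(x^*)\,v(x^*)v(x^*)'-\big(g_i(x)+Ar_j\big)\,v(x)v(x)',\\
W_{i+1}&=\Pi_{\mathcal W}\big(W_i+n_j^{-1/2}\,\Xi_i\big).
\end{align*}
The estimated rule is $g=n_j^{-1}\sum_ig_i$.
\item \textit{Match.} Start at $b_1=0$. For $i=1,\dots,n_j$, draw $I$ uniformly from $\{1,\dots,n_j\}$ and let
\begin{align*}
\xi_i&=Z_\theta\,g_I(x^*)\Lambda(b_i(x^*))\,v_2(x^*)-g_I(x)\Lambda(-b_i(x))\,v_2(x),\\
b_{i+1}&=\Pi_{\mathcal B}\big(b_i-\xi_i/(\lambda i)\big).
\end{align*}
Set $\widetilde\theta_j=\theta+b_{n_j+1}$.
\item Report $\widetilde\theta=\widetilde\theta_J$ and $\widetilde P=N_{\widetilde\theta}$.
\end{enumerate}

\begin{remark}[Cost]
The \textit{cost} of an estimator is the number of observations plus the number of operations on real numbers. Elementary functions and Gaussian or uniform draws have unit cost, and a symmetric eigendecomposition has cost polynomial in the size of the matrix. The projection $\Pi_{\mathcal W}$ sets negative eigenvalues to zero and then rescales if necessary.
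\end{remark}

\section{Finite--Sample Properties}\label{s:theory}
From now on, $C$ and $c$ denote positive constants that depend only on $\alpha$, unless stated otherwise.

\begin{asu}[Sampling]\label{as:1}
The observations are independent draws from $P_S$, $d\geq2$, and $P(S)\geq\alpha$ for a known $\alpha\in(0,1/2]$.
\end{asu}
This is the usual assumption in the literature. It places no bound on $\mu$ or on the condition number of $\Sigma$.

Call $p_*$ a \textit{$(K,\tau,\eta)$--barrier} for $(P,S)$ if it is a sum of squares of polynomials of degree at most $K$ and
\begin{align}
P(x\notin S,\ p_*(x)<1)&\leq\eta,\label{e:b1}\\
\E[\one_S\,p_*w^2]&\leq\tau\|w\|^2\quad\text{for all polynomials $w$ of degree at most 4.}\label{e:b2}
\end{align}

\begin{asu}[Barrier]\label{as:2}
There is a $(K,\tau,\eps^{C_*})$--barrier for $(P,S)$, where $\tau\in(0,1)$ and $C_*$ are constants that depend only on $\alpha$ and are fixed in Appendix~\ref{a:main}.
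\end{asu}
A barrier is large off $S$ and small on average on $S$. The estimator does not need to know it. The two requirements are of different strength: \eqref{e:b1} must hold almost exactly, while \eqref{e:b2} is needed only at a constant level $\tau$. A barrier with $\eta=0$ thus serves for every $\eps$.

\subsection{Control of Leakage}
Say that round $j$ \textit{starts well} if the conclusions of Lemma~\ref{l:naive} hold and either $j=1$ or $\|\widetilde\theta_{j-1}-\theta_0\|\leq r_{j-1}$. Put $\pi_j=2^{-(J-j)/2}/200$. Probabilities in the next two propositions are conditional on all earlier steps.

\begin{proposition}[Leakage of the estimated rule]\label{p:rule}
Let Assumptions~\ref{as:1}--\ref{as:2} hold and let round $j$ start well. With probability at least $1-\pi_j$, the rule from step (ii) satisfies
\begin{equation}\label{e:leak}
\E_Sg\geq\frac12,\qquad \int_{S^c}g\,u^2\,dQ_\theta\leq\frac{\lambda r_j}{4}\|u\|^2\quad\text{for all }u\in\Theta.
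\end{equation}
\end{proposition}
Step (ii) is an online gradient method, so on average it does as well as any fixed sum of squares in $\mathcal W$. The proof compares it with $p_*(1+u^2)$. Off $S$, this competitor gains at least $u^2$ at each accepted point where $p_*\geq1$. On $S$, the error of the simulator enters its loss only after multiplication by $p_*$, which is small there.

\subsection{Bias Correction and Convergence}
By \eqref{e:model}, the two terms of \eqref{e:match} agree on $S$ when $\theta+b=\theta_0$, whatever the rule $g$. Only the leakage remains.

\begin{proposition}[Bias correction]\label{p:match}
Let Assumption~\ref{as:1} hold, let round $j$ start well, and let $g$ satisfy \eqref{e:leak}. With probability at least $1-\pi_j$, $\|\widetilde\theta_j-\theta_0\|\leq r_j$.
\end{proposition}

\begin{theorem}[Convergence of the indirect truncation estimator]\label{t:main}
Under Assumptions~\ref{as:1}--\ref{as:2}, the estimator has cost at most $(dK)^{CK}/\eps^2$, and with probability at least $0.95$,
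\[
\|\widetilde\theta-\theta_0\|\leq\eps/20\qquad\text{and}\qquad\TV(\widetilde P,P)\leq\eps.
\]
\end{theorem}
The factor $\eps^{-2}$ is needed even without truncation.

\section{Application to Semialgebraic and Convex Truncation}\label{s:app}
A set has \textit{complexity $(k,D)$} if membership in it is a function of the signs of $k$ polynomials of degree at most $D$. Both the polynomials and the function are unknown.

\begin{theorem}[Sets defined by inequalities]\label{t:semi}
Let Assumption~\ref{as:1} hold and let $0<\eps\leq1/2$. For a suitable $K$ that depends on neither $d$ nor $\eps$, the estimator satisfies $\TV(\widetilde P,P)\leq\eps$ with probability at least $0.95$, at a cost of at most
\begin{enumerate}[label=(\alph*)]
\item $d^{C(\alpha,k,D)}/\eps^2$ if $S$ has complexity $(k,D)$;
\item $d^{C\log^6(3k)}/\eps^2$ if $S$ is an intersection of $k$ halfspaces.
\end{enumerate}
\end{theorem}
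The barrier is assembled from two polynomials. The first is at least one off $S$ and small on most of $S$, but may be very large on the rest. The second approximates the indicator of the region where the first is small. Lemma~\ref{l:glue} combines them without losing the inequality off $S$.

\begin{theorem}[Convex sets]\label{t:convex}
Let Assumption~\ref{as:1} hold, let $S$ be convex and let $e^{-d}\leq\eps\leq1/2$. There is an estimator $\widetilde P$ of cost at most
\[
\exp\big(Cd^{1/3}\log^{2/3}(d/\eps)\log d\big)
\]
that satisfies $\TV(\widetilde P,P)\leq\eps$ with probability at least $0.9$.
\end{theorem}
This estimator first thins the data with a known Gaussian weight. The retained points behave like a sample from a slightly narrower Gaussian law, truncated to the same set. It then runs the algorithm on them and undoes the weight.

To see why this helps, take $P$ standard. Narrowing it by a factor $e^{-s}$ amounts to dilating $S$ by $e^s$. A convex set with much Gaussian mass near its boundary gains probability quickly under dilation. Since probability is bounded by one, this cannot happen for most $s$ in an interval $[0,\beta]$. A random $s$ therefore admits a barrier of degree about $\beta^{-1}\log(d/\eps)$. Thinning costs about $\exp(\beta^2d)$, and the two exponents balance at $\beta^3=\log(d/\eps)/d$.

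\section{Lower Bound for Convex Truncation}\label{s:lower}
The next result shows that this balance is the right one, even with unlimited computation.

\begin{theorem}[Necessary sample size]\label{t:lower}
There are absolute constants $c>0$ and $d_0$ with the following property. Let $d\geq d_0$ and $e^{-d}\leq\eps\leq10^{-9}$. Suppose an estimator based on $n$ observations is within total variation $\eps$ of $P$ with probability at least $2/3$, for every $P=\mathcal N(\mu,I)$ and every convex $S$ with $P(S)\geq1/2$. Then
\[
n\geq\exp\big(c\,d^{1/3}\log^{2/3}(1/\eps)\big).
\]
\end{theorem}
The exponents in Theorems~\ref{t:convex} and~\ref{t:lower} differ by a factor of at most $C\log^{5/3}d$. The proof intersects many random convex sets, each of which removes so little that it is unlikely to affect two observations. The intersection then acts like independent thinning, and the thinning probability can be chosen to offset a shift in the mean.

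\section{Conclusion}\label{s:concl}
Selection bias can be removed without estimating the selection rule consistently. It suffices to match observed and simulated data through a rule that rarely accepts unobservable points. This gives polynomial time for sets of fixed complexity, and it determines the complexity of convex truncation up to logarithms in the exponent.

Three questions are left open. The first is whether the remaining powers of $\log d$ can be removed. The second is the dependence on $\alpha$, $k$ and $D$. It has not been optimized, the constants are large, and no numerical performance is claimed. The third is the extension to other populations: the matching step makes sense for any exponential family, but the barriers are built with Gaussian tools.

\appendix
\numberwithin{equation}{section}
\section{Auxiliary Results}\label{a:aux}
Polynomial degrees, convexity and log density ratios are preserved by affine maps. Except for Theorem~\ref{t:lower}, the proofs therefore use coordinates in which $P$ is the standard Gaussian law $\gamma$. The estimator does not use these coordinates.

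Two published inequalities are used throughout. For every Gaussian law $N$ and every nonzero polynomial $u$ of degree at most $m$, where $m\geq1$,
\begin{align}
\|u\|_{L^r(N)}&\leq(r-1)^{m/2}\|u\|_N&&(r\geq2),\label{e:hyper}\\
N(|u|\leq t\|u\|_N)&\leq C_0\,m\,t^{1/m}&&(t>0),\label{e:cw}
\end{align}
where $C_0$ is absolute. The first is hypercontractivity \citep[Chapter 5]{Janson}, and the second is from \citet[Theorem 8]{CW}.

For $R\geq1$, call two Gaussian laws \textit{$R$--close} if their log density ratio has $L^2$ norm at most $R$ under both.

\subsection{Proof of Lemma~\ref{l:poly}}
\begin{lemma}[Polynomials under Gaussian Laws]\label{l:poly}
Let $u$ have degree at most $m$.
\begin{enumerate}[label=(\alph*)]
\item If $0\leq f\leq1$ and $\E f\geq a>0$, then $\E[fu^2]\geq\frac a2\big(\frac a{2C_0m}\big)^{2m}\|u\|^2$.
\item If $N$ and $N'$ are $R$--close, then $N(E)\leq3N'(E)^{1/(12R)}$ for every event $E$, and $\|u\|_{N'}\leq(C_Rm)^m\|u\|_N$, where $C_R$ depends only on $R$.
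\item If $\Delta\in\Theta$ and $\|\Delta\|\leq1/40$, then $\|e^\Delta-1\|\leq4\|\Delta\|$. The law $N$ proportional to $e^\Delta P$ is Gaussian and $1$--close to $P$, and $\TV(N,P)\leq4\|\Delta\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{e:cw}, $|u|>(a/(2C_0m))^m\|u\|$ outside an event of probability $a/2$.

(b) A quadratic $q$ of $L^2$ norm at most $1/6$ under a Gaussian law has $r$th absolute moment at most $(r/6)^r$, by \eqref{e:hyper}. The mean of $e^{|q|}$ is then at most $\sum_{r\geq0}(e/6)^r\leq2$. Apply this to $q=\ell/(6R)$, where $\ell=\log(dN/dN')$. For $s\geq0$,
\[
N(E)\leq e^sN'(E)+N(\ell>s)\leq e^sN'(E)+2e^{-s/(6R)}.
\]
Taking $e^s=N'(E)^{-1/2}$ gives the first claim. By that claim with the roles exchanged and Chebyshev's inequality, $N'(|u|>s\|u\|_N)\leq1/2$ for some $s$ depending only on $R$. Now \eqref{e:cw} under $N'$ gives $\|u\|_{N'}\leq s(2C_0m)^m\|u\|_N$.

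(c) The same exponential bound gives $\E e^{4|\Delta|}\leq2$. Hence
\[
\|e^\Delta-1\|\leq\|\Delta\|_4\|e^{|\Delta|}\|_4\leq3\cdot2^{1/4}\|\Delta\|\leq4\|\Delta\|.
\]
So $z=\E e^\Delta\in[0.9,1.1]$ and $2\TV(N,P)\leq\E|e^\Delta-1|+|z-1|\leq8\|\Delta\|$. The log density ratio $\ell=\Delta-\log z$ has $\|\ell\|\leq0.14$ and $\|\ell\|_N^2\leq\|\ell\|_4^2\|e^\Delta\|/z\leq1$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:naive}}
Bounds of the following kind appear in \citet{DGTZ}.
\begin{lemma}[The Naive Estimator]\label{l:naive}
With $\lceil Cd^2\rceil$ observations, the following hold with probability at least $0.99$:
\begin{equation}\label{e:naive}
|\widehat\mu|\leq C,\qquad C^{-1}I\preceq\widehat\Sigma\preceq CI,\qquad\|\widehat\Sigma-I\|_F\leq C,
\end{equation}
and $\widehat P$ is $R$--close to $P$, where $R$ depends only on $\alpha$.
\end{lemma}
\begin{proof}
If $\E u=0$, then $|\E_Su|\leq\alpha^{-1/2}\|u\|$. Taking linear and quadratic $u$ gives $|\E_Sx|\leq\alpha^{-1/2}$ and $\|\E_Sxx'-I\|_F\leq(2/\alpha)^{1/2}$. Every unit projection of $P_S$ has density at most $1/\alpha$, and hence variance at least $\alpha^2/12$. The mean and covariance matrix of $P_S$ therefore satisfy \eqref{e:naive}. The sample first and second moments from $n_0$ observations have mean squared errors at most $d/(\alpha n_0)$ and $3d^2/(\alpha n_0)$. Markov's inequality gives \eqref{e:naive}.

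Under $\gamma$, the log density ratio of $\mathcal N(m,\Omega^{-1})$ to $\gamma$ has mean and variance
\begin{equation}\label{e:kl}
\tfrac12\{\tr(I-\Omega)+\log\det\Omega-m'\Omega m\}\quad\text{and}\quad\tfrac12\|I-\Omega\|_F^2+|\Omega m|^2.
\end{equation}
When the eigenvalues of $\Omega$ lie in $[1/C,C]$, both are $O(\|I-\Omega\|_F^2+|m|^2)$. This bounds the norm under $P$. In coordinates that standardize $\widehat P$, the parameters of $P$ also satisfy bounds of the form \eqref{e:naive}, which bounds the norm under $\widehat P$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:herm}}
Let $T_tF(x)=\int F(e^{-t}x+\sqrt{1-e^{-2t}}\,z)\,\gamma(dz)$. This operator multiplies the Hermite component $F_j$ of degree $j$ by $e^{-tj}$.

\begin{lemma}[Approximation with Polynomial Weights]\label{l:herm}
Let $0\leq F\leq1$, let $t,\delta\in(0,1]$ and let $m\geq1$. Put $G=T_tF$, and let $G_K$ be its Hermite expansion up to degree $K$. If
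\[
K\geq\frac2t\Big\{(m+1)\log\frac{2m}t+\log\frac e\delta\Big\},
\]
then $\|w(G-G_K)\|\leq\delta\|w\|$ for every polynomial $w$ of degree at most $m$.
\end{lemma}
\begin{proof}
For $j\geq1$, H\"older's inequality, \eqref{e:hyper} and $\|F_j\|\leq1$ give
\[
\|wF_j\|\leq\|w\|_{2j+2}\|F_j\|_{2+2/j}\leq(2j+1)^{m/2}(1+2/j)^{j/2}\|w\|\leq e(3j)^{m/2}\|w\|.
\]
Since $(3j)^{m/2}e^{-tj/2}\leq(2m/t)^{m/2}$ and $\sum_{j>K}e^{-tj/2}\leq(2/t)e^{-tK/2}$,
\[
\|w(G-G_K)\|\leq\sum_{j>K}e^{-tj}\|wF_j\|\leq e(2m/t)^{m+1}e^{-tK/2}\|w\|.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{l:glue}}
\begin{lemma}[Assembling a Barrier]\label{l:glue}
Let $p_0$ be a sum of squares of polynomials of degree at most $m$, with $p_0\geq1$ almost everywhere off $S$. Take $G$, $\delta$ and $K$ as in Lemma~\ref{l:herm}, with $m+4$ in place of $m$. Then $p_*=2(1-G_K)^2+2G_K^2p_0$ is a $(K+m,\tau',0)$--barrier, where
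\[
\tau'=324\big\{\|\one_S(1-G)\|+\|\one_SGp_0\|+\delta^2(1+\|p_0\|)\big\}.
\]
\end{lemma}
\begin{proof}
Where $p_0\geq1$, $p_*\geq2(1-G_K)^2+2G_K^2\geq1$. Because $0\leq G\leq1$,
\[
p_*\leq4(1-G)+4Gp_0+4(G-G_K)^2(1+p_0).
\]
Let $w$ have degree at most 4 and $\|w\|=1$, so that $\|w^2\|\leq81$ by \eqref{e:hyper}. Multiply the display by $\one_Sw^2$ and take expectations. Bound the first two terms by the Cauchy--Schwarz inequality. For the third, apply Lemma~\ref{l:herm} to each square in $w^2(1+p_0)$. This gives $4\delta^2\E[w^2(1+p_0)]\leq324\delta^2(1+\|p_0\|)$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:erosion}}
Let $S_h$ be the set of points $x$ such that the closed ball of radius $h$ around $x$ lies in $S$.

\begin{lemma}[Boundary Mass under a Random Dilation]\label{l:erosion}
Let $S$ be closed and convex with nonempty interior, and put $\psi(s,h)=\gamma(e^sS_h)$. For $0<\beta\leq1$ and $h>0$,
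\[
\frac1\beta\int_0^\beta\{\psi(s,0)-\psi(s,h)\}\,ds\leq\frac{9h}{\sqrt\beta}.
\]
\end{lemma}
\begin{proof}
Exhaust the interior of $S$ by increasing polytopes $S'$. Since $S'_h\subset S_h$ and $\gamma(e^sS')\uparrow\gamma(e^sS)$, it suffices to treat $S=\{x:\nu_l'x\leq b_l\text{ for all }l\}$, with finitely many distinct unit vectors $\nu_l$.

The set $e^sS_u$ is then the polytope with offsets $c_l=e^s(b_l-u)$, and $\psi$ is Lipschitz on $[0,\beta]\times[0,h]$. Let $\sigma_l$ be the integral of the Gaussian density over facet $l$ of this polytope. Where $\psi>0$, the function $\psi$ is continuously differentiable, with
\[
-\partial_u\psi=e^s\sum_l\sigma_l,\qquad\partial_s\psi=\sum_lc_l\sigma_l.
\]
The prisms $\{x+y\nu_l:x\in\text{facet }l,\ y>0\}$ are disjoint, because $x$ is the point of the polytope nearest to $x+y\nu_l$. Adding their Gaussian measures gives
\[
\sum_l\sigma_l\,\mathsf M(c_l)\leq1,\qquad\mathsf M(c)=\int_0^\infty e^{-cy-y^2/2}dy.
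\]
The Mills ratio satisfies $\mathsf M(c)\geq1/(1+c)$ for $c\geq0$ and $\mathsf M(c)\geq1+|c|$ for $c<0$. Checking $c<0$, $0\leq c<M$ and $c\geq M$ separately shows that $1\leq2M\,\mathsf M(c)+c/M$ for every $M\geq1$. Hence
\[
-\partial_u\psi\leq e\sum_l\sigma_l\leq e\,(2M+\partial_s\psi/M).
\]
The outer inequality also holds almost everywhere on $\{\psi=0\}$, where the gradient vanishes. Integrate it over the rectangle and use $0\leq\psi\leq1$:
\[
\int_0^\beta\{\psi(s,0)-\psi(s,h)\}\,ds\leq eh(2M\beta+1/M).
\]
Take $M=\beta^{-1/2}$.
\end{proof}

\section{Proofs of Main Results}\label{a:main}
Suppose round $j$ starts well, and write $\theta=\widetilde\theta_{j-1}$ and $\Delta=\theta-\theta_0$. By Lemma~\ref{l:naive} for $j=1$ and Lemma~\ref{l:poly}(c) for $j\geq2$,
\begin{equation}\label{e:start}
\tfrac12\leq Z_\theta\leq\tfrac2\alpha,\quad N_\theta\text{ is $R$--close to }P,\quad\|\Delta\|\leq Cr_j,\quad\int\Delta^2dQ_\theta\leq C.
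\end{equation}
By Lemma~\ref{l:poly}(b), the norms $\|\cdot\|$ and $\|\cdot\|_{\widehat P}$ are equivalent on $\Theta$ up to a factor $C$. Fix $R_1$ so that \eqref{e:start} implies $-\Delta\in\mathcal B$.

Next let $g$ be any rule with $\E_Sg\geq1/2$. There is a constant $C'$ such that $P_S(|b|>C')\leq1/4$ for all $b\in\mathcal B$. Lemma~\ref{l:poly}(a), with $f=\one_S\,g\,\one\{|b|\leq C'\}$ and $a=\alpha/4$, then gives $\lambda\in(0,1]$ depending only on $\alpha$ such that
\begin{equation}\label{e:sc}
\mathcal L''(b)[u,u]\geq\E_S[g\Lambda'(b)u^2]\geq\lambda\max\{\|u\|^2,\|u\|_{\widehat P}^2\}\qquad(b\in\mathcal B,\ u\in\Theta).
\end{equation}
Put $\zeta=\lambda/16$. The remaining constants are chosen below in the order $A$, $\tau$, $C_*$, $C_1$. The definition of $n_j$ gives
\begin{equation}\label{e:nj}
B^2/\sqrt{n_j}\leq4000\,r_j\pi_j/B.
\end{equation}

\subsection{Proof of Proposition~\ref{p:rule}}
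\begin{proof}
Write $n=n_j$, $r=r_j$ and $\kappa=Ar$. Let $\overline\Xi_i$ be the mean of $\Xi_i$ given the earlier iterations.

\noindent\textbf{Step 1: Regret.} The vector $v$ has at most $(d+1)^{K+2}$ entries. By \eqref{e:start}, Lemma~\ref{l:poly}(b) and \eqref{e:hyper}, each entry has fourth moment at most $K^{CK}$ under $P_S$ and under $N_\theta$. The conditional mean of $\|\Xi_i\|_F^2$ is therefore at most $B^2$ if $C_1$ is large. As in \citet{Zink}, expanding $\|W_{i+1}-W\|_F^2$ and summing over $i$ gives, for all $W\in\mathcal W$,
\[
\frac1n\sum_i\langle\Xi_i,W-W_i\rangle\leq\frac1{2\sqrt n}\Big(B^2+\frac1n\sum_i\|\Xi_i\|_F^2\Big).
\]
Replacing $\Xi_i$ by $\overline\Xi_i$ changes the left side by at most
\[
B\Big\|\frac1n\sum_i(\Xi_i-\overline\Xi_i)\Big\|_F+\Big|\frac1n\sum_i\langle\Xi_i-\overline\Xi_i,W_i\rangle\Big|.
\]
These are martingale averages, and each of the two terms has mean at most $B^2/\sqrt n$. By Markov's inequality and \eqref{e:nj}, for large $C_1$ the following holds with probability at least $1-\pi_j$:
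\begin{equation}\label{e:regret}
\frac1n\sum_i\langle\overline\Xi_i,W-W_i\rangle\leq\zeta r\qquad\text{for all }W\in\mathcal W.
\end{equation}
The rest of the proof is deterministic.

\noindent\textbf{Step 2: A competitor.} Fix $u\in\Theta$ with $\|u\|=1$ and put $p=p_*(1+u^2)$. This is a sum of squares of polynomials of degree at most $K+2$, so $p=v'Wv$ for some $W\succeq0$. By \eqref{e:b2} and $\|u\Delta\|\leq9\|\Delta\|$,
\begin{equation}\label{e:pb}
\E[\one_Sp]\leq2\tau,\qquad\E[\one_Sp\Delta^2]\leq82\tau\|\Delta\|^2.
\end{equation}
Apply Lemma~\ref{l:poly}(a) and (b) to each square in $p$. This gives
\[
\|W\|_F\leq\tr W=\int p\,d\widehat P\leq K^{CK}\E[\one_Sp]\leq B
\]
for large $C_1$, so $W\in\mathcal W$.

\noindent\textbf{Step 3: Separating $S$ from its complement.} On $S$, $Q_\theta=e^\Delta P_S$. With $\varrho=e^\Delta-1$,
\[
\langle\overline\Xi_i,W-W_i\rangle=\int_{S^c}g_i(p-p_i)\,dQ_\theta+\E_S[g_i(p-p_i)\varrho]-\kappa\E_Sp+\kappa\E_Sp_i.
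\]
Since $p\geq0$, $\varrho\geq\Delta$ and $0\leq g_ip_i\leq\min\{1,p_i\}$,
\[
g_ip\varrho\geq-p|\Delta|,\qquad g_ip_i\varrho\leq\tfrac\kappa2p_i+(\varrho-\tfrac\kappa2)_+.
\]
Let $E=S^c\cap\{p_*<1\}$. On $S^c$, $g_i(p-p_i)\geq g_iu^2-(1+u^2)\one_E$. Average over $i$, write $\bar p=n^{-1}\sum_ip_i$, and use \eqref{e:regret}:
\begin{multline}\label{e:key}
\int_{S^c}gu^2dQ_\theta+\frac\kappa2\E_S\bar p\\
\leq\zeta r+\E_S(\varrho-\tfrac\kappa2)_++\E_S[p(\kappa+|\Delta|)]+\int_E(1+u^2)\,dQ_\theta.
\end{multline}

\noindent\textbf{Step 4: The three remainders.} For $j\geq2$, use $(\varrho-\kappa/2)_+\leq\varrho^2/(2\kappa)$ and Lemma~\ref{l:poly}(c). These bound the first remainder by $32r/(\alpha A)$. For $j=1$, we have $r=1/40$, and by \eqref{e:start} it is at most
\[
Q_\theta\big(\Delta>\log(1+A/80)\big)\leq C/\log^2(1+A/80).
\]
Choose $A\geq1$ so that both bounds are at most $\zeta r$.

By \eqref{e:pb}, \eqref{e:start} and the Cauchy--Schwarz inequality, the second remainder is at most $(\tau/\alpha)(2Ar+13\|\Delta\|)\leq C\tau Ar$. Choose $\tau$ so that this is at most $\zeta r$.

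By \eqref{e:start}, \eqref{e:hyper} and Lemma~\ref{l:poly}(b), the third remainder is at most $CN_\theta(E)^{1/2}\leq C\eps^{C_*/(24R)}$. Since $\eps\leq1/2$ and $r\geq\eps/40$, this is at most $\zeta r$ for large $C_*$.

The right side of \eqref{e:key} is thus at most $4\zeta r=\lambda r/4$, for every unit $u$. This proves the second part of \eqref{e:leak}. Also $1-g_i\leq p_i$, so $\E_S(1-g)\leq\E_S\bar p\leq8\zeta/A\leq1/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:match}}
\begin{proof}
Let $b_0=\theta_0-\theta\in\mathcal B$. By \eqref{e:model} and \eqref{e:match}, $\mathcal L'(b_0)[u]=\int_{S^c}g\Lambda(b_0)u\,dQ_\theta$. Apply \eqref{e:leak} to $u$ and to the constant $1$. The Cauchy--Schwarz inequality then gives $|\mathcal L'(b_0)[u]|\leq\lambda r_j\|u\|/4$.

Let $b^\circ$ minimize $\mathcal L$ over $\mathcal B$. Then $\mathcal L'(b^\circ)[b^\circ-b_0]\leq0$, and by \eqref{e:sc},
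\[
\lambda\|b^\circ-b_0\|^2\leq\big(\mathcal L'(b^\circ)-\mathcal L'(b_0)\big)[b^\circ-b_0]\leq\lambda r_j\|b^\circ-b_0\|/4.
\]
Hence $\|b^\circ-b_0\|\leq r_j/4$.

The vector $\xi_i$ is conditionally unbiased for the gradient of $\mathcal L$ at $b_i$, and its second moment is at most $Cd^2\leq B^2$. Let $a_i$ be the mean of $\|b_i-b^\circ\|_{\widehat P}^2$. As in \citet{NJLS}, \eqref{e:sc} and the optimality of $b^\circ$ give
\[
a_{i+1}\leq(1-2/i)a_i+B^2/(\lambda i)^2.
\]
Multiplying by $i(i-1)$ and summing over $2\leq i\leq n_j$ yields $a_{n_j+1}\leq B^2/(\lambda^2n_j)$. By norm equivalence, Markov's inequality and \eqref{e:nj}, for large $C_1$ we have $\|b_{n_j+1}-b^\circ\|\leq r_j/2$ with probability at least $1-\pi_j$. Finally, $\widetilde\theta_j-\theta_0=b_{n_j+1}-b_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
\begin{proof}
By Lemma~\ref{l:naive}, the two propositions and induction on $j$, $\|\widetilde\theta_J-\theta_0\|\leq r_J\leq\eps/20$ except with probability $0.01+2\sum_j\pi_j<0.05$. Lemma~\ref{l:poly}(c) gives the bound in total variation. The number of iterations is $2\sum_jn_j\leq CB^6/\eps^2$, and each has cost $(dK)^{CK}$.
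\end{proof}

\subsection{Proof of Theorem~\ref{t:semi}}
\begin{proof}
By Theorem~\ref{t:main}, it suffices to find barriers with $\eta=0$. In each part we choose $p_0$ and $G=T_tF$ so that the three terms in Lemma~\ref{l:glue} are as small as required for $\tau'\leq\tau$.

\noindent\textbf{Part (a).} Discard zero polynomials and normalize the others so that $\|q_l\|=1$. Write $q=(q_1,\dots,q_k)$. Up to a null set, $S=\{\operatorname{sign}q\in\mathcal A\}$ for some nonempty $\mathcal A\subset\{-1,1\}^k$. For $a\in(0,1/2]$, let
\[
Y=\{y:\operatorname{sign}y\in\mathcal A,\ 2a\leq|y_l|\leq1/(2a)\text{ for all }l\},\qquad F=\big(1-\operatorname{dist}(q,Y)/a\big)_+.
\]
By \eqref{e:cw} and Chebyshev's inequality,
\[
\|\one_S(1-F)\|^2\leq k\{C_0D(2a)^{1/D}+4a^2\}.
\]
Fix $a$ to make this small. Where $F>0$, we have $\operatorname{sign}q\in\mathcal A$ and $a\leq|q_l|\leq1/a$ for all $l$.

Let $\omega\in(0,1)$. By the Weierstrass theorem there is a polynomial $\chi$ with $|\chi|\leq2$ on $[-2/a,2/a]$, $\chi\geq1$ on $[-2/a,0]$ and $\chi^2\leq\omega/2$ on $[a,2/a]$. Put $\varphi(y)=\chi(y)^2+(ay/2)^{2i}$, where $4^{-i}\leq\omega/2$. Then $\varphi\geq1$ on $(-\infty,0]$, $\varphi\leq5$ on $[-1/a,1/a]$ and $\varphi\leq\omega$ on $[a,1/a]$. Define the sum of squares
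\[
p_0=\sum_{s\in\{-1,1\}^k\setminus\mathcal A}\ \prod_{l=1}^k\varphi(-s_lq_l).
\]
Almost everywhere off $S$, the term with $s=\operatorname{sign}q$ is at least one. Where $F>0$, every term has a factor at most $\omega$, so $p_0\leq10^k\omega$. Fix $\omega$ to make this small. The degree of $p_0$, and by \eqref{e:hyper} its norm $\|p_0\|_4$, are now bounded in terms of $(\alpha,k,D)$.

Let $X$ and $X'$ be standard Gaussian vectors with correlation $e^{-t}$. The Hermite expansion shows that $q_l(X)-q_l(X')$ has second moment at most $2Dt$. By Jensen's inequality, $\|F-G\|^2\leq2kDt/a^2$. Since $|F-G|\leq1$,
\[
\|\one_S(1-G)\|\leq\|\one_S(1-F)\|+\|F-G\|,\qquad\|Gp_0\|\leq10^k\omega+\|F-G\|^{1/2}\|p_0\|_4.
\]
Choose $t$ and then $\delta$ small. All choices, and hence the degree of the barrier, depend only on $(\alpha,k,D)$.

\noindent\textbf{Part (b).} Write $S=\{\nu_l'x\leq b_l,\ l\leq k\}$ with $|\nu_l|=1$. For a small constant $a$, set
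\[
L=\log(3k),\quad h=a/\sqrt L,\quad U=L/(ah),\quad t=h/U,\quad m=\lceil U^2/40\rceil.
\]
Since $P(S)\geq\alpha$, we have $b_l\geq-U$ for small $a$. Put $c_l=\min\{b_l,U\}$ and
\[
S(u)=\{\nu_l'x\leq c_l-u,\ l\leq k\},\qquad E=\{\max_l|\nu_l'x|\leq U\}.
\]
Then $S\cap E\subset S(0)$ and $P(E^c)\leq2ke^{-U^2/2}$. Define
\[
F=\one_{S(3h)},\qquad p_0=\sum_l\Big(1+\frac{\nu_l'x-c_l}{2U}\Big)^{2m}.
\]
Off $S$, $p_0\geq1$. On $E\cap S(0)$ each base lies in $[0,1]$, so $p_0\leq k$. On $E\cap S(h)$, $p_0\leq ke^{-mh/U}\leq ke^{-L/(40a)}$. For small $a$ we have $m\leq U^2/32$, and \eqref{e:hyper} gives
\[
\|p_0\|_4\leq k\Big(\frac32+\frac{\sqrt{8m}}{2U}\Big)^{2m}\leq k4^m\leq4ke^{U^2/16}.
\]
By H\"older's inequality, $\|\one_{E^c}p_0\|\leq8k^2e^{-U^2/16}$.

On $E$, replacing $x$ by $e^{-t}x$ moves each $\nu_l'x$ by at most $tU=h$. The noise in $T_t$ exceeds $h$ in a given direction with probability at most $e^{-h^2/(4t)}=e^{-L/(4a)}$. Therefore
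\[
G\leq e^{-L/(4a)}\ \text{ on }E\setminus S(h),\qquad1-G\leq ke^{-L/(4a)}\ \text{ on }E\cap S(5h).
\]
Nazarov's inequality \citep{CCK} states that $P(S(0)\setminus S(u))\leq u(\sqrt{2\log k}+2)$. Combining these bounds,
\begin{align*}
\|\one_S(1-G)\|^2&\leq2ke^{-U^2/2}+18a+ke^{-L/(4a)},\\
\|\one_SGp_0\|&\leq ke^{-L/(40a)}+8k^2e^{-U^2/16}.
\end{align*}
Both tend to zero as $a\to0$, uniformly in $k$. Fix $a$. Then $m\leq CL^3$ and $1/t\leq CL^2$, and $\delta=e^{-CL^3}$ makes the third term small. The barrier has $K\leq CL^5\log(2L)$, so $(dK)^{CK}\leq d^{CL^6}$ after enlarging $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:convex}}
\begin{proof}
The boundary of $S$ is a null set, so assume $S$ is closed. Let $\tau$ and $C_*$ be the constants of Assumption~\ref{as:2} for $\alpha/2$. For a small constant $c_1$ and a large constant $C_2$, put
\[
\beta=c_1\Big(\frac{\log(d/\eps)}d\Big)^{1/3}\leq2c_1,\qquad\Gamma=d^{1/3}\log^{2/3}(d/\eps)\leq2d,\qquad\eps'=\frac{\eps}{C_2d}.
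\]
Compute the naive estimator and condition on the event in Lemma~\ref{l:naive}. Let $\widehat\Omega=\widehat\Sigma^{-1}$ and $q(x)=(x-\widehat\mu)'\widehat\Omega(x-\widehat\mu)$. Draw $s$ uniformly from $[0,\beta]$ and put $\varsigma=e^{2s}-1\leq4\beta$. Let $P^s$ be the law proportional to $e^{-\varsigma q/2}P$.

\noindent\textbf{Step 1: The narrower law.} We have $P^s=\mathcal N(m_s,V_s)$ with
\[
V_s^{-1}=I+\varsigma\widehat\Omega=e^{2s}I+\varsigma(\widehat\Omega-I),\qquad m_s=\varsigma V_s\widehat\Omega\widehat\mu.
\]
So $V_s\preceq I$ and $\|V_s^{-1}-e^{2s}I\|_F+|m_s|\leq C\beta$. By \eqref{e:kl} and Pinsker's inequality, both $P^s$ and $\mathcal N(0,V_s)$ are within total variation $C\beta$ of $\mathcal N(0,e^{-2s}I)$.

The point $x_0=\E_Sx$ lies in $S$ and has $|x_0|\leq\alpha^{-1/2}$. By convexity, $e^sS\supset S+(e^s-1)x_0$. Hence, for small $c_1$,
\[
P^s(S)\geq\gamma(e^sS)-C\beta\geq\gamma(S)-C\beta\geq\alpha/2.
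\]

\noindent\textbf{Step 2: A barrier for $(P^s,S)$.} For a small constant $a$, set $h=a\sqrt\beta$, $\sigma=ah$ and $t=\frac12\log(1+\sigma^2)$. Let $X\sim P^s$ and $Y\sim\mathcal N(0,V_s)$ be independent, and define $G(x)=\Pr(x+\sigma Y\in S_h)$.

If $x\notin S$, there is a unit vector $\nu$ with $\nu'y\leq\nu'x-h$ for all $y\in S_h$. Therefore $G\leq e^{-1/(2a^2)}\leq1/4$ off $S$. The same bound holds if $Y$ has law $\mathcal N(0,e^{-2s}I)$. Put
\[
\mathcal D(s)=\int_S(1-G)\,dP^s=\Pr(X\in S,\ X+\sigma Y\notin S_h).
\]
Giving $X$ and $Y$ the law $\mathcal N(0,e^{-2s}I)$ changes this probability by at most $C\beta$. After that change, $X+\sigma Y$ has law $\mathcal N(0,e^{-2(s-t)}I)$. In the notation of Lemma~\ref{l:erosion},
\[
\mathcal D(s)\leq C\beta+\psi(s,0)-\psi(s-t,h)+e^{-1/(2a^2)}.
\]
Since $0\leq\psi\leq1$, $\int_0^\beta\{\psi(s,h)-\psi(s-t,h)\}\,ds\leq t\leq a^4\beta$. Lemma~\ref{l:erosion} now gives
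\[
\frac1\beta\int_0^\beta\mathcal D(s)\,ds\leq C\beta+9a+a^4+e^{-1/(2a^2)}.
\]
By Markov's inequality, $a$ and $c_1$ can be fixed so that $648\sqrt{\mathcal D(s)}\leq\tau/2$ with probability at least $0.99$. Condition on such an $s$.

In coordinates that standardize $P^s$, $G$ is the convolution of an indicator $\one_{S'}$ with $\mathcal N(0,\sigma^2I)$. Equivalently, $G=T_t\one_{e^{-t}S'}$. Apply Lemma~\ref{l:herm} in these coordinates, with $m=4$ and $16\delta^2=\min\{\tau,(\eps')^{C_*}\}$. Since $t\geq c\beta$, it holds with a known degree
\[
K\leq C\beta^{-1}\log(d/\eps)\leq C\Gamma.
\]
Let $p_*=4(1-G_K)^2$. Off $S$, $p_*<1$ implies $|G-G_K|>1/4$, an event of $P^s$--probability at most $16\delta^2$. For $w$ of degree at most 4 with $\|w\|_{P^s}=1$,
\[
\int_Sp_*w^2\,dP^s\leq8\int_S(1-G)^2w^2\,dP^s+8\delta^2\leq648\sqrt{\mathcal D(s)}+8\delta^2\leq\tau.
\]
So Theorem~\ref{t:main} applies to $(P^s,S)$ with accuracy $\eps'$. Its cost is at most a known number $n$ with $\log n\leq C\Gamma\log d$.

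\noindent\textbf{Step 3: Thinning.} Keep each new observation $x$ with probability $\min\{1,e^{-\varsigma(q(x)-q_0)/2}\}$, where
\[
q_0=d-C_3\big(\beta d+\sqrt{d\log n}\big).
\]
Without the minimum, the density of the retained points would be exactly that of $P^s(\cdot\mid S)$. With it, their law is within total variation $P^s(q<q_0\mid S)$ of that law.

Under $P^s$, the mean of $q$ is at least $\tr(\widehat\Omega V_s)\geq d-C\sqrt d-C\beta d$. After diagonalization, $q$ is a sum of $d$ independent nonnegative variables with second moments at most $C$. The inequality $e^{-y}\leq1-y+y^2/2$ for $y\geq0$ and Chernoff's bound show that $q$ falls $z$ below its mean with probability at most $e^{-cz^2/d}$. For large $C_3$, therefore, $P^s(q<q_0\mid S)\leq1/(100n)$. The first $n$ retained points can thus be coupled with an exact sample, with failure probability at most $0.01$.

By \eqref{e:naive}, $\|q-d\|\leq C\sqrt d$, so $P_S(q\leq d+C\sqrt d)\geq1/2$ for a larger $C$. The probability of keeping an observation is then at least
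\[
\tfrac12\exp\big\{-C\beta\big(\beta d+\sqrt{d\log n}\big)\big\}\geq\exp\{-C(\beta^2d+\log n)\}\geq\exp(-C\Gamma\log d).
\]
By Markov's inequality, $\exp(C\Gamma\log d)$ observations yield $n$ retained points with probability at least $0.99$. Stop with failure otherwise.

\noindent\textbf{Step 4: Undoing the weight.} Let $\widetilde\theta$ be the output of the algorithm on the retained points, and report $\widetilde P=N_{\widetilde\theta+\varsigma q/2}$. With probability at least $0.9$ overall, $\widetilde P$ is proportional to $e^\Delta P$ for some $\Delta\in\Theta$ with $\|\Delta\|_{P^s}\leq\eps'$. Expanding $\Delta$ in Hermite polynomials of $z=V_s^{-1/2}(x-m_s)$ gives
\[
|\Delta(x)|\leq\eps'\big(1+\sqrt d+|z|+|z|^2\big).
\]
Hence $\|\Delta\|\leq Cd\eps'$, where $C$ does not depend on $C_2$. This is at most $\eps/40$ for large $C_2$, and Lemma~\ref{l:poly}(c) completes the proof.
\end{proof}

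\subsection{Proof of Theorem~\ref{t:lower}}
\begin{proof}
Write $x=(\xi,y)\in\R^{d'}\times\R$, where $d'=d-1$. Set
\[
\delta=5\eps,\quad L=\tfrac1{16}(d')^{1/3}\log^{2/3}(1/\eps),\quad a=8L/d',\quad u_\pm=d'\pm2\sqrt{d'L}.
\]
For large $d_0$ we have $25\leq L\leq d/16$, so $a\leq1$ and $u_->0$. Also $a(u_+-u_-)=\frac12\log(1/\eps)$. Let $P_\pm$ be the Gaussian law with identity covariance matrix and mean $(0,\pm\delta)$. Then $\TV(P_+,P_-)=2\Phi(\delta)-1>2\eps$.

\noindent\textbf{Step 1: Two log--convex functions.} For $u\geq u_-$ and $|y|\leq2$, define
\[
H_\pm(u,y)=\frac{e^{a(u-u_+)}}{200}+\delta(7+y^2\pm y),\qquad f_\pm(u,y)=e^{-au/2}H_\pm(u,y).
\]
On $[-2,2]$, the function $7+y^2\pm y$ is positive and at most $13$. It is log--convex there because $2(7+y^2\pm y)\geq(2y\pm1)^2$. So $f_\pm$ is a sum of two log--convex functions and is log--convex.

The first term of $H_\pm$ is at least $\sqrt\eps/200\geq65\eps=13\delta$, so it is at least as large as the second. This makes $f_\pm$ nondecreasing in $u$. Since $\max\{|\xi|^2,u_-\}$ is convex in $\xi$, the function
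\[
\varphi_\pm(x)=f_\pm\big(\max\{|\xi|^2,u_-\},y\big)
\]
is log--convex on the convex set $\mathcal C=\{|\xi|^2\leq u_+,\ |y|\leq2\}$.

\noindent\textbf{Step 2: Random convex sets.} Let $\mathcal P$ be a Poisson process of points $(w,t)\in\R^{d'}\times(0,\infty)$. Its intensity $\mathsf m$ is the product of standard Gaussian measure and Lebesgue measure. Define the closed convex set
\[
S_\pm=\big\{x\in\mathcal C:\varphi_\pm(x)e^{\sqrt a\,w'\xi}\leq t\text{ for all }(w,t)\in\mathcal P\big\}.
\]
A point $x\in\mathcal C$ belongs to $S_\pm$ exactly when $\mathcal P$ misses $E_x=\{(w,t):t<\varphi_\pm(x)e^{\sqrt a\,w'\xi}\}$. The intensity of this set is
\[
h_\pm(x)=\mathsf m(E_x)=\varphi_\pm(x)e^{a|\xi|^2/2}.
\]
It equals $H_\pm(|\xi|^2,y)$ when $|\xi|^2\geq u_-$, and it is at most $0.01$ on $\mathcal C$.

The mean of $P_\pm(\mathcal C\setminus S_\pm)$ is therefore at most $0.01$. Moreover $P_\pm(\mathcal C^c)\leq1/(2L)+0.05\leq0.07$, by Chebyshev's inequality for $|\xi|^2$. Markov's inequality shows that $P_\pm(S_\pm)\geq1/2$ with probability at least $0.975$.

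For $x,\tilde x\in\mathcal C$, bounding a minimum by a geometric mean gives
\[
\mathsf m(E_x\cap E_{\tilde x})\leq\sqrt{h_\pm(x)h_\pm(\tilde x)}\;e^{-a|\xi-\tilde\xi|^2/8}.
\]
Put $E_x=\emptyset$ for $x\notin\mathcal C$. For independent $x,\tilde x\sim P_\pm$, the mean of the left side is at most
\begin{equation}\label{e:coll}
(1+a/2)^{-d'/2}\leq e^{-ad'/8}=e^{-L}.
\end{equation}

\noindent\textbf{Step 3: The two experiments are close.} Draw $N=100n$ independent points $x_i$ from $P_\pm$. Record $x_i$ if it lies in $S_\pm$, and record a blank otherwise. Let $\mathsf R_\pm$ be the law of the $N$ records, averaged over $\mathcal P$. Let $\mathsf I_\pm$ be their law when, instead, each $x_i\in\mathcal C$ is recorded independently with probability $e^{-h_\pm(x_i)}$.

Given the $x_i$, the sets $E_i^\circ=E_{x_i}\setminus\bigcup_{l\neq i}E_{x_l}$ are disjoint, so the events that $\mathcal P$ misses them are independent. Consider the scheme that records $x_i\in\mathcal C$ when $\mathcal P$ misses $E_i^\circ$. It is within total variation $\sum_{i\neq l}\mathsf m(E_{x_i}\cap E_{x_l})$ of each of the other two schemes. By \eqref{e:coll}, $\TV(\mathsf R_\pm,\mathsf I_\pm)\leq2N^2e^{-L}$.

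Under $\mathsf I_\pm$ the records are independent, and a nonblank record has subdensity
\[
\one_{\mathcal C}(x)\,(2\pi)^{-d/2}\exp\big\{-|x|^2/2-\delta^2/2\pm\delta y-h_\pm(x)\big\}.
\]
On $\{|\xi|^2\geq u_-\}$ the terms $\pm\delta y$ cancel, so the two subdensities coincide. The complement of that set has $P_\pm$--probability at most $e^{-L}$, by the bound $\Pr(\chi^2_{d'}\leq d'-2\sqrt{d'L})\leq e^{-L}$ of \citet[Lemma 1]{LM}. Thus $\TV(\mathsf I_+,\mathsf I_-)\leq2Ne^{-L}$, and
\[
\TV(\mathsf R_+,\mathsf R_-)\leq6N^2e^{-L}.
\]

\noindent\textbf{Step 4: Testing.} Condition on $\mathcal P$ and suppose $P_\pm(S_\pm)\geq1/2$. In an infinite sequence of draws, the first $n$ nonblank records form a sample from $P_\pm(\cdot\mid S_\pm)$. By Markov's inequality, they occur within $N$ draws with probability at least $0.98$.

Apply the estimator to them and report the sign of the nearer of $P_+$ and $P_-$. Under either sign, this test is correct with probability at least $0.975\,(2/3-0.02)>0.62$. Hence $\TV(\mathsf R_+,\mathsf R_-)\geq0.24$, and Step 3 gives
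\[
n\geq e^{L/2}/500\geq e^{L/4}.\qedhere
\]
\end{proof}
\end{document}
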